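\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Growth degree under nonnegative Ollivier curvature]{The growth degree of a graph with nonnegative Ollivier curvature is an integer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a graph of bounded geometry and nonnegative Ollivier curvature the largest ball of radius $r$ has $r^{k+o(1)}$ vertices, where $k$ is an integer. This integer is the asymptotic dimension of the graph, and some local limit of the graph is quasi-isometric to $\Z^k$. Neither symmetry nor volume doubling is assumed. As applications, we determine the fastest rate of decay of the heat kernel and show that every group quasi-isometric to such a graph is virtually abelian.
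\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
On a complete manifold of nonnegative Ricci curvature, the estimates of Li and Yau \cite{LY} show that $p_t(x,x)$ is comparable to the reciprocal of the volume of $B_x(\sqrt t)$. Bauer, Hua and Yau \cite{BHY} obtained an upper bound of this kind on graphs from their Davies--Gaffney--Grigor'yan Lemma. They left open how far curvature controls the volumes that appear in it. A graph comes with no dimension, so the first question is whether nonnegative curvature produces one.

For Cayley graphs there is a classical model for such a statement.

\begin{thm}[Bass, Guivarc'h, Gromov \cite{Bass,Gui,Gro}]
If a finitely generated group has polynomial growth, then its balls have size comparable to $r^k$ for an integer $k$.
\end{thm}

Without symmetry, every real exponent $k\ge1$ occurs among graphs of bounded degree. We show that nonnegative curvature can take the place of symmetry.

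Upper bounds on the growth are by now available. Under conditions of Bakry--\'Emery type, volume doubling was proved in \cite{HLLY,GHH,DLZa}. For Ollivier's curvature \cite{Oll,LLY}, the question of a volume comparison is Problem L in \cite{Oll2}. Salez \cite{Sal} excluded expanders and Zhou \cite{Zhou} proved subexponential growth. Polynomial growth was proved by Bai, Cheng and Hua \cite{BCHa} and by Ding, Liu and Zhou \cite{DLZb}; both papers also report an announced proof by Brena, Hutchcroft and M\"unch. See \cite{Sharp} for sharp exponents and \cite{Cheng} for doubling when there are finitely many triangles. These results bound the exponent in terms of the vertex degrees or the jump rates. The actual exponent and the large-scale geometry are known for vertex-transitive graphs, which are quasi-isometric to $\Z^k$ by the work of Brena, Hutchcroft and M\"unch \cite{BHM} and Brena and Bru\`e \cite{BB}. That argument passes through the structure theory of groups of polynomial growth.

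In this paper we identify the growth degree of every graph of bounded geometry and nonnegative Ollivier curvature, and we find the Euclidean region responsible for it.

\subsection{Main results and organization of the paper}
The definitions are collected in Section \ref{s:setting}. We write
$$\V_G(r)=\sup_{x\in V}|B_x(r)|$$
for the growth function of $G$. The lattice $\Z^k$ carries its standard edges.

\begin{thm}[Integer growth degree]\label{t:growth}
Let $G$ be an infinite connected graph of bounded geometry and nonnegative Ollivier curvature. There is an integer $k\ge1$ such that for every $\eta>0$
\begin{equation}\label{e:main}
\V_{\Z^k}(r)\le\V_G(r)\le C(G,\eta)\,r^{k+\eta}\qquad\text{for all }r\ge1.
\end{equation}
\end{thm}

\begin{thm}[Euclidean limit]\label{t:flat}
With $G$ and $k$ as in Theorem \ref{t:growth}, some local limit of $G$ is quasi-isometric to $\Z^k$.
\end{thm}

There is no constant in the lower bound of \eqref{e:main}. This gives a comparison theorem in which one radius controls all others.

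\begin{coro}\label{c:one}
Let $G$ be as above. If $\V_G(R)<\V_{\Z^{n+1}}(R)$ for a single radius $R$, then $\V_G(r)\le r^{n+o(1)}$ as $r\to\infty$.
\end{coro}

\begin{rem}
\begin{enumerate}[(a)]
\item The graph $\Z^{n+1}$ shows that the hypothesis of Corollary \ref{c:one} is sharp for every $R$. The case $R=1$ says that $k$ is at most half the maximal degree.
\item In Section \ref{s:app} we show that $k$ is the asymptotic dimension of $G$ and that $\inf_xp_t(x,x)=t^{-k/2+o(1)}$.
\item The theorems concern the supremum over all centers. We do not determine the growth about a fixed center, we do not remove $\eta$, and we neither use nor prove volume doubling.
\end{enumerate}
\end{rem}

The proof follows almost linear maps to $\R^k$, called charts, from a large scale down to the scale of an edge. The use of such maps and the induction on their number are inspired by Cheeger--Colding \cite{CC} and Kapovitch--Wilking \cite{KW}. On manifolds, Bochner's formula makes a splitting map persist at small scales. Ollivier curvature provides no such formula. Instead we prove a dichotomy: at a smaller scale, either a chart with one more coordinate exists, or the error of the given chart is halved. The second alternative is an excess decay in the style of De Giorgi. It comes from differentiating a monotone function along geodesics that are placed by a controlled coupling.

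Section \ref{s:coupling} contains the estimates for the random walk. In Section \ref{s:charts} we introduce charts, and in Section \ref{s:step} we prove the dichotomy. The main theorems are proved in Section \ref{s:proof} and applied in Section \ref{s:app}.

\subsection{Setting}\label{s:setting}
Let $G=(V,E)$ be a connected graph with graph distance $d$, symmetric edge weights $\mu_{xy}$ and vertex measure $m$. Put $q(x,y)=\mu_{xy}/m(x)$ and
$$\Delta f(x)=\sum_{y\sim x}q(x,y)(f(y)-f(x)).$$
\emph{Bounded geometry} means that $m$ lies between two positive constants and that
$$q(x,y)\ge q_0>0\ \text{ for }x\sim y,\qquad\sum_yq(x,y)\le D.$$
In particular the degrees are bounded. Following \cite{MW}, $G$ has \emph{nonnegative Ollivier curvature} if $\Delta f(y)\le\Delta f(x)$ whenever $x\sim y$, $f$ is $1$-Lipschitz and $f(y)-f(x)=1$. For the normalized Laplacian of an unweighted graph this is nonnegative Lin--Lu--Yau curvature.

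We write $P_t=e^{t\Delta}$, $X_t$ for the associated random walk, $\nu_t^x$ for its law when started at $x$, and $p_t(x,y)=\nu^x_t(y)/m(y)$. The $L^1$-Wasserstein distance is $W_1$. A \emph{local limit} of $G$ is a limit of rooted graphs $(G,x_n)$, in the sense that the balls of each fixed radius stabilize and their weights converge. Local limits inherit bounded geometry, nonnegative curvature and upper bounds on $\V$.

Unless stated otherwise, constants depend only on the constants of bounded geometry.

\section{Couplings and a distance on space-time}\label{s:coupling}

\subsection{The controlled coupling}
The material of this subsection is known; see \cite{Mun,Zhou,BCHb}, and \cite{ATW} for coupling by change of measure.

By Kantorovich duality \cite{MW}, there is a Markov coupling $(X_t,Y_t)$ of two walks, which move together once they meet, whose generator satisfies $\LL d\le0$. For $x\ne y$ fix a neighbor $y^-$ of $y$ that is closer to $x$. Replace each jump $(x,y)\to(x',y^-)$ with $x'\neq x$ by two jumps of the same rate, to $(x',y)$ and to $(x,y^-)$. This does not increase $\LL d$. We may therefore assume that the \emph{distinguished jump} $(x,y)\to(x,y^-)$ has rate at least $q_0$. The total rate is at most $2D$, and $d_t=d(X_t,Y_t)$ jumps by at most $2$.

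It follows that $W_1(\nu_t^x,\nu_t^y)\le d(x,y)$. If $f$ is $1$-Lipschitz, then $P_{t-s}f(X_s)$ is a martingale with jumps at most $1$. Hence
\begin{equation}\label{e:conc}
\operatorname{Var}f(X_t)\le Dt,\qquad\E e^{\lambda(f(X_t)-\E f(X_t))}\le e^{D\lambda^2t}\quad(|\lambda|\le1).
\end{equation}
For $R\ge1$ let $T_R$ be the first time at which $d_t=0$ or $d_t\ge R$. Since $\LL[d(2R+4-d)]\le-q_0$ for $0<d<R$, optional stopping gives
\begin{equation}\label{e:TR}
\PP(d_{T_R}>0)\le d_0/R,\qquad\E T_R\le CRd_0 .
\end{equation}
Taking $R=\sqrt t$ we obtain M\"unch's estimate
\begin{equation}\label{e:TV}
\|\nu_t^x-\nu_t^y\|_1\le Cd(x,y)/\sqrt t .
\end{equation}

Now change the rate of the distinguished jump by a constant $\beta\ge-q_0$ until the walks meet, and call the new law $\PP^\beta$. Under $\PP^\beta$ the process $X$ is still the random walk, and $d_t$ has the additional drift $-\beta$. The density of $\PP^\beta$ up to time $t$ has second moment at most $e^{\beta^2t/q_0}$. So, for events $\mathcal E$ determined by time $t$,
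\begin{equation}\label{e:tilt}
\PP^\beta(\mathcal E)\le e^{\beta^2t/2q_0}\,\PP(\mathcal E)^{1/2}.
\end{equation}

\begin{lemma}\label{l:contig}
If $d(x,y)\le A\sqrt t$ and $\nu_t^x(S)\ge\gamma$, then $\nu_t^y(S)\ge c(A,\gamma)>0$.
\end{lemma}
\begin{proof}
For $\beta=b/\sqrt t$ the walks fail to meet by time $t$ with $\PP^\beta$-probability at most $A/b$. Thus $\nu_t^x(S)\le A/b+e^{b^2/2q_0}\nu_t^y(S)^{1/2}$. Take $b=2A/\gamma$.
\end{proof}

\subsection{Concentration of the heat kernel}
We have no bound of order $\sqrt t$ on the displacement of the walk. The next lemma replaces it: the heat kernel is concentrated at scale $\sqrt t$ about some center, possibly far from the starting point. The duality in the proof follows Ledoux \cite{Led}.

\begin{lemma}\label{l:spread}
Two independent walks $X,X'$ from the same vertex satisfy $\E d(X_t,X_t')\le C\sqrt t$.
\end{lemma}
\begin{proof}
Fix $x$ and write $t=s+\tau$. Let $g_z(y)=\nu_\tau^y(z)$ and $\phi_z=\operatorname{sign}(g_z-\nu_t^x(z))$. Then $\E_x|g_z(X_s)-\nu_t^x(z)|$ is the covariance of $g_z(X_s)$ and $\phi_z(X_s)$. With $\nabla_{xy}f=f(y)-f(x)$, this covariance equals
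$$\int_0^s\E_x\sum_yq(X_u,y)\,\nabla_{X_uy}P_{s-u}g_z\;\nabla_{X_uy}P_{s-u}\phi_z\,du .$$
By \eqref{e:TV}, on every edge $|\nabla P_{s-u}\phi_z|\le C/\sqrt{s-u}$ and $\sum_z|\nabla P_{s-u}g_z|\le C/\sqrt\tau$. Summing over $z$ gives
$$\E_x\|\nu_\tau^{X_s}-\nu_t^x\|_1\le C\sqrt{s/\tau}.$$
So for $s=c\tau$, with $c$ small, there is a vertex $y$ with $\|\nu_\tau^y-\nu_t^x\|_1\le1$. By \eqref{e:conc} and Chebyshev's inequality, the means of a $1$-Lipschitz function under these two measures differ by at most $6\sqrt{Dt}$. That is, $W_1(\nu_\tau^y,\nu_t^x)\le6\sqrt{Dt}$. Hence $\sigma(t)=\sup_x\E_xd(X_t,X'_t)$ satisfies
$$\sigma(t)\le\sigma(t/(1+c))+12\sqrt{Dt}.$$
Iterate, and use $\sigma(t)\le2Dt$ for small $t$.
\end{proof}

\subsection{Space-time}
The following point of view is borrowed from Bamler's metric flows \cite{Bam}. From now on a \emph{point} is an element $x$ of $\R\times V$, and $s(x)$ is its time. A \emph{slice} is a set of points with the same time. We apply $d$ to simultaneous points. The walk from a point $x$ is viewed as a path of points, so $X_t$ has time $s(x)+t$. For $t=s(y)-s(x)\ge0$ put
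$$\rho(x,y)=\sqrt t+\E_xd(X_t,y),\qquad N(x,r)=\{y:s(y)\ge s(x),\ \rho(x,y)\le r\}.$$
The sets $N(x,r)$ are compact, and $\rho=d$ for simultaneous points. Since $P_t$ preserves $1$-Lipschitz functions, $\rho$ satisfies the triangle inequality. For the same reason,
\begin{equation}\label{e:quad}
d(x',y')\le\rho(x,x')+d(x,y)+\rho(y,y')
\end{equation}
when $s(x)=s(y)\le s(x')=s(y')$. In particular the slices of $N(x,r)$ have diameter at most $2r$.

\begin{lemma}\label{l:H}
There is $H\ge2$ such that $\big\|\sup_{t\le r^2}\rho(x,X_t)\big\|_{L^4}\le Hr/2$ for all $x$ and all $r\ge1$. In particular, the walk stays in $N(x,Hr)$ for time $r^2$ with probability at least $15/16$.
\end{lemma}
\begin{proof}
Lemma \ref{l:spread} and \eqref{e:conc} give $\|\rho(x,X_t)\|_4\le C\sqrt t$ for $t\ge1$. The supremum over $t\le2$ is at most a constant plus the number of jumps. Divide $[0,r^2]$ dyadically, down to intervals with length in $[1,2)$. By the triangle inequality, the norm in question is at most $C\sum_{j\ge0}2^{j/4}2^{-j/2}r$.
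\end{proof}

A function $u$ on $[s_0,s_1]\times V$ is called \emph{caloric} if $\partial_su+\Delta u=0$. Thus $u(X_t)$, stopped on leaving a compact set, is a martingale. For a set $N$ of points, $\nabla u(N)$ is the set of all values $\pm(u(y)-u(x))$, where $x\in N$ and $y$ is a simultaneous neighbor of $x$. The same notation is used for vector-valued maps.

\begin{lemma}\label{l:basic}
Let $r,A\ge1$.
\begin{enumerate}[(a)]
\item Let $x,z\in N(p,Ar)$ with $s(x)\le s(z)$, and let $S$ be a slice of time at least $s(z)+r^2$. If the walk from $z$ hits $S$ with probability at least $\gamma$, then the walk from $x$ does so with probability at least $c(A,\gamma)$.
\item If the walk from each point of a slice $S'$ hits a slice $S$ with probability at least $\gamma$, then $|S'|\le C|S|/\gamma$.
\item There is $C_0$ such that, if $u$ is caloric and $|\nabla u|\le1$ on $N(x,C_0r)$, then $|u(y)-u(x)|\le C_0r$ for $y\in N(x,r)$.
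\end{enumerate}
\end{lemma}
\begin{proof}
(a) With probability at least $15/16$, the walk from $x$ is within $(H+2)Ar$ of $z$ at time $s(z)$. Apply Lemma \ref{l:contig}.

(b) The measure $m$ is invariant and comparable to counting measure.

(c) Stopped on leaving $N(x,Hr)$, the martingale $u(X_t)$ has variance at most $Dr^2$ for $t\le r^2$. So some $y'\in N(x,Hr)$ of time $s(y)$ has $|u(y')-u(x)|\le2\sqrt Dr$. A geodesic from $y$ to $y'$ has length at most $(H+1)r$ and lies in $N(x,(H+2)r)$.
\end{proof}

\section{Charts}\label{s:charts}

\subsection{Definition and conventions}
Given unit vectors $a_1,\dots,a_k\in\R^k$ with $|\det(a_i)|\ge2^{-k}$, define Euclidean norms
$$\|w\|_i^2=|w|^2+\langle w,a_i\rangle^2,$$
with inner products $\langle\cdot,\cdot\rangle_i$. On the unit ball, $\|\cdot\|_i$ attains its maximum $\sqrt2$ only at $\pm a_i$. So we can fix $\lambda_k\in(1,\sqrt2)$, depending only on $k$, such that
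\begin{equation}\label{e:indep}
|w_i|\le1\text{ and }\|w_i\|_i\ge\lambda_k\text{ for all }i\quad\Longrightarrow\quad|\det(w_i)|\ge3^{-k}.
\end{equation}
Let $L$ be a large constant, which is fixed after Lemma \ref{l:frames} and does not depend on $k$.

\begin{defi}
Let $\eps>0$. A \emph{$(k,\eps)$-chart at $(p,r)$} is a caloric map $\Phi:[s(p),s(p)+L^2r^2]\times V\to\R^k$, together with vectors $a_i$ as above, such that $|\nabla\Phi|\le1$ on $N(p,Lr)$ and
$$\Lambda_i(p,Lr)\le\Lambda_i(p,r)+\eps,\qquad\Lambda_i(p,r)\ge\lambda_k+\sqrt\eps\qquad(1\le i\le k).$$
Here $\Lambda_i(p,r)=\max\{\|w\|_i:w\in\nabla\Phi(N(p,r))\}$. For $k=0$ the conditions are empty. A \emph{$k$-sequence} is a sequence of $(k,\eps_n)$-charts at $(p_n,r_n)$ with $\eps_n\to0$ and $r_n\to\infty$.
\end{defi}

Until the end of Section \ref{ss:decay} we fix a $k$-sequence and a nonprincipal ultrafilter, along which all limits are taken. We use the following conventions.
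\begin{itemize}
\item The index $n$ is dropped. Lengths and values of $\Phi$ are measured in units of $r_n$, times in units of $r_n^2$, and $s(p)=0$.
\item Points and sets depend on $n$. Scales such as $\delta$ and $\theta$ have positive limits, and $o(1)$ and $O(\eps)$ refer to the limit in $n$ with these scales fixed.
\item Statements hold for almost all $n$. An estimate proved for every sequence of points therefore holds uniformly in the point.
\end{itemize}

Write $\Lambda_i=\Lambda_i(p,L)$. Choose $w_i\in\nabla\Phi(N(p,1))$ attaining $\Lambda_i(p,1)$, and put
$$v_i=\Lambda_iw_i/\|w_i\|_i,\qquad u_i=\Lambda_i^{-2}\langle v_i,\Phi\rangle_i,\qquad v_{k+i}=-v_i,\qquad u_{k+i}=-u_i .$$
Then $|v_i|\le1+o(1)$ and $|\det(v_1,\dots,v_k)|\ge3^{-k}$. Also $|\nabla u_i|\le1$ on $N(p,L)$, and $u_i$ has slope at least $1-\eps$ on some edge meeting $N(p,1)$. For simultaneous points define
$$\psi_i(x,y)=d(x,y)-u_i(y)+u_i(x).$$
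This is additive along geodesics. We only consider pairs joined by a geodesic in $N(p,L)$. For these, $\psi_i\ge0$ and, with $\ell=d(x,y)$,
\begin{equation}\label{e:direction}
|\Phi(y)-\Phi(x)-\ell v_i|^2\le4\ell\,\psi_i(x,y),
\end{equation}
as one sees by expanding the square in the norm $\|\cdot\|_i$. Under the coupling, $\psi_i(X_t,Y_t)$ is a supermartingale.

We call $(x,y)$ an \emph{$i$-pair} of length $\ell$ if $\psi_i(x,y)=O(\eps)$. It will be essential that this error is linear in $\eps$.

\subsection{Constructing and moving pairs}

\begin{lemma}\label{l:exist}
There is a constant $L_1$ such that, if $L\ge L_1+2$, then for each $i\le2k$ there is an $i$-pair of length $1+o(1)$ with first point in $N(p,L_1)$.
\end{lemma}
\begin{proof}
In this proof we use the original units. Start the coupling from an edge $(x,y)$ with $x\in N(p,2r)$ and $\psi_i(x,y)\le\eps$. Let $J$ be least with $2^J\ge r$, and put $\tau_j=T_{\min(2^j,r)}$.

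Let $j<J$. By \eqref{e:TR}, the walks are still apart at time $\tau_j$ with probability at most $2^{-j}$. By \eqref{e:TR} and the Markov property, $4^{-j}(\tau_{j+1}-\tau_j)$ has a uniform exponential tail, conditionally on the past. Apply Lemma \ref{l:H} for the time $\lambda4^j$. It shows that $X$ leaves $N(X_{\tau_j},\lambda2^j)$ by time $\tau_{j+1}$ with conditional probability at most $C\lambda^{-2}$. We take $\lambda=B(r/2^j)^{3/4}$ and sum over $j$. Thus $X$ leaves $N(x,7Br)$ by time $T_r$ with probability at most
$$CB^{-2}\sum_{j<J}2^{-j}(2^j/r)^{3/2}\le\frac1{4r},$$
if the constant $B$ is large.

Let $T$ be the minimum of $T_r$ and this exit time. Then $\E\psi_i(X_T,Y_T)\le\eps$ and
$$\E d_T\ge\E[u_i(Y_T)-u_i(X_T)]\ge1-\eps .$$
Since $d_T\le r+2$, with probability at least $1/(2r)$ there is no exit and $d_T\ge r$. One such outcome has $\psi_i\le2\eps r$. Take $L_1=7B+2$.
\end{proof}

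\begin{lemma}[Steering]\label{l:steer}
For each $A\ge1$ there is $A'$ with the following property. Let $(x,y)$ be an $i$-pair of length $\ell$ with $N(x,\ell+A'\delta)\subset N(p,L)$. Let $z$ be simultaneous with $x$, and suppose that
$$d(x,z)\le A\delta,\qquad|\ell-\ell'|\le A\delta,\qquad\ell,\ell'\ge\delta/A .$$
Then there is an $i$-pair $(x',y')$ of time $s(x)+\delta^2$ and length $\ell'+o(1)$ with
$$x'\in N(z,H\delta),\qquad y'\in N(y,A'\delta),\qquad\psi_i(x',y')\le A'\psi_i(x,y).$$
\end{lemma}
We call $z$ the \emph{target} and $\delta$ the \emph{scale} of this move.
\begin{proof}
Run the coupling for time $\delta^2$ under $\PP^\beta$, where $\beta=-b/(\delta r_n)$ in the original units. By Lemmas \ref{l:contig} and \ref{l:H}, $X_{\delta^2}\in N(z,H\delta)$ with probability at least $c=c(A)$, whatever $b$ is. Until the walks meet,
$$d_t=\ell+bt/\delta-K_t+M_t .$$
Here $K_t\ge0$ is the time integral of $-\LL d$, and $M$ is a $\PP^\beta$-martingale with $\E^\beta M_t^2\le8Dt$. By Doob's inequality we can choose $b=b(A)\ge2A+2$ so that, outside an event of probability $c/4$,
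$$|M_t|\le\frac\delta{2A}\ \text{ for }t\le\frac{\delta^2}{\sqrt b},\qquad|M_t|\le\frac{\sqrt b\,\delta}2\ \text{ for }t\le\delta^2 .$$

Let $T$ be the minimum of $\delta^2$ and the exit times of $X$ from $N(x,B\delta)$ and of $Y$ from $N(y,B\delta)$. Up to time $T$ we have $d_t\le\ell+2B\delta+o(1)$, by \eqref{e:quad}. Under $\PP$, optional stopping gives
$$\E\psi_i(X_T,Y_T)+\E K_T=\psi_i(x,y)=o(1).$$
By Lemma \ref{l:H} and \eqref{e:tilt}, we can choose $B=B(A)$ so that the following hold outside an event of $\PP^\beta$-probability $c/4$: there is no exit, $\psi_i(X_T,Y_T)\le B\psi_i(x,y)$, and $K_T\le\delta/(4A)$.

Take an outcome with all these properties. The walks do not meet, and $d_{\delta^2}\ge\ell+A\delta\ge\ell'$. Let $x'=X_{\delta^2}$, and let $y'$ lie at distance $\ell'+o(1)$ from $x'$ on a geodesic to $Y_{\delta^2}$. Shortening a pair does not increase $\psi_i$, so $A'=3B+A+1$ works.
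\end{proof}

A \emph{$\delta$-track} is a finite sequence of points $z_j$ with $s(z_{j+1})=s(z_j)+\delta^2$ and $\rho(z_j,z_{j+1})\le6H\delta$.

\begin{lemma}\label{l:track}
If $d(y,y')\le\ell$ and $\delta\le\ell$, there is a $\delta$-track from $y$ with at most $2\ell/\delta$ steps that ends in $N(y',H\sqrt{2\ell\delta})$.
\end{lemma}
\begin{proof}
Let $J=\lceil\ell/\delta\rceil$. By Lemma \ref{l:H}, the walk from $y'$ has a sample $y_0,\dots,y_J$, taken at intervals $\delta^2$, that stays in $N(y',H\delta\sqrt J)$ and satisfies $\sum_j\rho(y_j,y_{j+1})\le2HJ\delta$. Put $z_0=y$. To define $z_{j+1}$, take a point of $N(z_j,H\delta)$ at the next time. Move it along a geodesic towards $y_{j+1}$ by $5H\delta$, or until it arrives. If it does not arrive, \eqref{e:quad} gives
$$d(z_{j+1},y_{j+1})\le d(z_j,y_j)+\rho(y_j,y_{j+1})-3H\delta .$$
This cannot happen $J$ times, so $z_j=y_j$ for some $j\le J$.
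\end{proof}

A \emph{$\delta$-frame at $z$} consists of an $i$-pair of length $\delta+o(1)$ for each $i\le2k$, all simultaneous with $z$, whose first points lie within $2H\delta$ of $z$. Fix a point $o\in N(p,H\sqrt{L_1^2+3})$ of time $L_1^2+3$, and put $U=N(o,1)$.

\begin{lemma}\label{l:frames}
If $L$ is large enough, then for every $z\in U$ and $\delta\le1$ there is a $\delta$-frame at a point of $N(z,3H\delta)$ of time at most $s(z)+2\delta^2$.
\end{lemma}
\begin{proof}
Steering all pairs with a common target gives two operations.
\begin{enumerate}[(i)]
\item For $\delta''\in[\delta'/2,2\delta']$, a $\delta'$-frame at $y$ yields a $\delta''$-frame at a point of $N(y,H\delta'')$ of time $s(y)+(\delta'')^2$.
\item The pairs of a $\delta'$-frame can follow a $\delta'$-track, with their first points within $7H\delta'$ of it. One further move makes them a frame again.
\end{enumerate}

Let $\delta_0=2^{-J}\delta$ with $J$ large, and let $\delta_1\in(1/2,1]$ be a power of two times $\delta_0$. Let $\tau<4/3$ be the sum of the squares of $\delta_1,\delta_1/2,\dots,\delta_0$. One move, of scale between $1$ and $L_1+2$, takes each pair of Lemma \ref{l:exist} to the time $s(z)-\tau$. The pairs are then at bounded distance from each other. So a second move, of scale $\delta_1$, makes them a $\delta_1$-frame. Repeated halving by (i) gives a $\delta_0$-frame at time $s(z)$ and at bounded distance from $z$.

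By Lemma \ref{l:track} and (ii), we get a $\delta_0$-frame at a point of $N(z,C\sqrt{\delta_0})$. Now double $J$ times by (i). This adds at most $2H\delta$ to $\rho$ and at most $4\delta^2/3$ to the time, which proves the claim for large $J$. The number of moves is bounded independently of $n$, so the errors remain $O(\eps)$.

All moves take place in $N(p,C)$, where $C$ depends only on $D$ and $q_0$. It suffices that $L\ge C$.
\end{proof}

We now fix $L$ so that this holds and $L\ge H\sqrt{L_1^2+3}+3$. Then $N(o,2)\subset N(p,L-1)$.

\subsection{The image of the random walk}

\begin{lemma}\label{l:krylov}
\begin{enumerate}[(a)]
\item If a $k$-sequence exists, then $k\le C$.
\item Let $k\ge1$ and $z\in U$. Let $Z_t=\Phi(X_t)-\Phi(o)$ until the walk from $z$ leaves $U$. Afterwards continue $Z$ by an independent Brownian motion of covariance $D\cdot I$. For almost every $t\in(0,1)$, the limit law of $Z_t$ is absolutely continuous.
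\end{enumerate}
\end{lemma}
\begin{proof}
Let $\xi$ be a unit vector with $|\langle\xi,v_i\rangle|\ge\gamma$ for some $i$, and put $u=\langle\xi,\Phi\rangle$. We claim that for small $\delta$ the walk from any $y\in U$, stopped on leaving $N(p,L)$, satisfies
\begin{equation}\label{e:elliptic}
\E(u(X_{3\delta^2})-u(y))^2\ge c(\gamma)\delta^2,
\end{equation}
with $c(\gamma)$ independent of $k$.

By Lemma \ref{l:frames} and \eqref{e:direction}, some $x\in N(y,6H\delta)$ of time at most $s(y)+2\delta^2$ has $|u(x)-u(y)|\ge\gamma\delta/3$. Up to time $s(y)+3\delta^2$, the martingale $u$ along the walk from $x$ has variance at most $3D\delta^2$. So at that time $|u-u(y)|\ge\gamma\delta/6$ with probability at least $c(\gamma)$. Lemma \ref{l:basic}(a) transfers this to the walk from $y$. Stopping has probability $O(\delta^4)$, and \eqref{e:elliptic} follows.

(a) Let $\xi_1,\dots,\xi_k$ be the Gram--Schmidt basis of $v_1,\dots,v_k$. The numbers $|\langle\xi_i,v_i\rangle|$ are at most $1+o(1)$ and have product at least $3^{-k}$. So at least half of them exceed $1/10$. Summing \eqref{e:elliptic} over these gives $c(1/10)k/2\le3D$.

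(b) By the determinant bound, \eqref{e:elliptic} holds for all unit $\xi$ with $c=c(k)$. The martingales $Z$ have jumps $o(1)$, and their predictable brackets $Q$ satisfy $0\le Q'\le D\cdot I$. Hence $(Z,Q)$ is tight, and its limit is a continuous martingale together with its bracket.

The Brownian continuation can only increase the bracket. So \eqref{e:elliptic} gives $\E[Q_{t+3\delta^2}-Q_t\mid\mathcal F_t]\ge c\delta^2I$, and this passes to the limit. Letting $\delta\to0$, we find $cI/3\le Q'_t\le D\cdot I$ almost surely, for almost every $t$. For continuous martingales with such bounds, Krylov's estimate \cite[Ch.~2, \S3]{Kry} states that
$$\E\int_0^1|f(t,Z_t)|\,dt\le C(k)\|f\|_{L^{k+1}(\R\times\R^k)} .$$
This proves (b).
\end{proof}

\section{From one scale to the next}\label{s:step}
In this section constants may also depend on $k$. Fix $\eps'>0$ so small that $\sqrt2-\eps'\ge\lambda_{k+1}+\sqrt{\eps'}$. We call the $k$-sequence \emph{saturated} if there are no $z\in U$ and fixed $\theta\in(0,1/2]$ with a $(k+1,\eps')$-chart at $(z,\theta)$.

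\subsection{A saturated chart determines the heat kernel}

\begin{lemma}\label{l:inject}
There are constants $\alpha\in(0,1)$ and $C$ with the following property. If the sequence is saturated, then for simultaneous $y,y'\in N(o,\alpha)$ and every $\tau>0$,
$$W_1(\nu_\tau^y,\nu_\tau^{y'})\le C|\Phi(y)-\Phi(y')|+o(1).$$
\end{lemma}
\begin{proof}
Let $s=s(y)$. Applying the heat semigroup to a Kantorovich potential, we get a caloric function $g$ on $[s,s+\tau]\times V$ with $|\nabla g|\le1$ and $g(y)-g(y')=W_1(\nu_\tau^y,\nu_\tau^{y'})$. We first show that $g$ is locally almost a linear function of $\Phi$. We then travel from $y$ towards $y'$ while keeping $\Phi$ almost constant.

\textbf{Step 1.} \emph{For each small $\eta>0$ there is $\theta>0$ such that for every $z\in U$ of time in $[s,s+\tau/2]$ there is $\xi_z\in\R^k$ with}
\begin{equation}\label{e:locallinear}
|\xi_z|\le C,\qquad|\nabla(g-\langle\xi_z,\Phi\rangle)|\le C\eta\quad\text{on }N(z,\theta).
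\end{equation}

Let $\Psi=(\Phi,g)$. For $0\le j\le J$ let $K_j$ be the convex hull of $\nabla\Psi(N(z,L^j\theta))$, where $L^J\theta=\min(1,\sqrt{\tau/2})$. These are increasing symmetric convex subsets of the ball of radius $2$ in $\R^{k+1}$.

Suppose that $K_0$ contains the ball of radius $\eta$. If $J=J(k,\eta,\eps')$ is large, compactness in the Hausdorff metric gives $j<J$ with $(1-\eps'/2)K_{j+1}\subset K_j$. Apply a linear map that makes the unit ball the ellipsoid of least volume containing $K_{j+1}$. By John's theorem \cite{John} there are unit vectors $a_l\in K_{j+1}$ and weights $c_l>0$ with $\sum c_la_l\otimes a_l=I$. By the Cauchy--Binet formula, some $k+1$ of them have squared determinant at least
$$(k+1)!/(k+1)^{k+1}\ge4^{-k-1}.$$
For the associated norms, the maxima over $K_{j+1}$ equal $\sqrt2$, and those over $K_j$ are at least $\sqrt2-\eps'$. This is a $(k+1,\eps')$-chart at $(z,L^j\theta)$, contrary to saturation.

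Hence there is a unit vector $(\xi,b)$ with $|\nabla(\langle\xi,\Phi\rangle+bg)|\le\eta$ on $N(z,\theta)$. Evaluate this along a frame inside $N(z,\theta)$, which exists by Lemma \ref{l:frames}. We get $|\langle\xi,v_i\rangle|\le\eta+|b|+o(1)$ for all $i$. So $|b|\ge c$ when $\eta$ is small, and we take $\xi_z=-\xi/b$.

\textbf{Step 2.} Let $\delta$ be small, and take a $\delta$-frame at $z_0\in N(y,3H\delta)$ from Lemma \ref{l:frames}. Apply Lemma \ref{l:track} to $z_0$ and a simultaneous point of $N(y',2H\delta)$. This gives a $\delta$-track $z_0,\dots,z_I$ with $I\le C\alpha/\delta$ and $z_I\in N(y',C\sqrt\delta)$. Write
$$\Phi(z_0)-\Phi(z_j)=\sum_{i=1}^{2k}c_j^iv_i,\qquad c_j^i\ge0,\qquad c^i_jc^{k+i}_j=0\ \ (i\le k).$$
By Lemma \ref{l:basic}(c), $|c^i_{j+1}-c^i_j|\le C\delta$. Put $y_j^0=z_j$. We construct $i$-pairs $(x_j^i,y_j^i)$ of time $s(z_j)$ and length $\delta+c_j^i+o(1)$ such that
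\begin{equation}\label{e:chain}
d(y_j^{i-1},x_j^i)\le(H+A_{i-1})\delta,\qquad\rho(y_j^i,y_{j+1}^i)\le A_i\delta .
\end{equation}
Here $A_0=6H$, and the constants $A_1,\dots,A_{2k}$ do not depend on $j$, $\delta$ or $\alpha$.

For $j=0$ use the frame. To pass from $j$ to $j+1$, steer the $i$-th pair at scale $\delta$ with target $y_j^{i-1}$. Lemma \ref{l:steer} gives the second inequality of \eqref{e:chain}, with $A_i$ determined by $A_{i-1}$. It also gives $x_{j+1}^i\in N(y_j^{i-1},H\delta)$. By \eqref{e:quad}, the first inequality then holds for $j+1$. The whole construction lies in $N(o,C\alpha)$, which is contained in $U$ if $\alpha$ is small.

\textbf{Step 3.} Let $\sigma_j=y_j^{2k}$ be the end of the chain. By \eqref{e:direction} and \eqref{e:chain},
$$|\Phi(\sigma_j)-\Phi(z_0)|\le C\delta,\qquad\rho(\sigma_j,\sigma_{j+1})\le A_{2k}\delta .$$
Divide this sequence into at most $C/\theta$ blocks, each of at most $\theta/(C_0A_{2k}\delta)$ steps. By \eqref{e:locallinear} and Lemma \ref{l:basic}(c), $g$ changes by at most $C\eta l\delta+C\delta$ over a block of $l$ steps. Hence
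$$|g(\sigma_I)-g(\sigma_0)|\le C\eta+C\delta/\theta .$$
Moreover $\rho(y,\sigma_0)\le C\delta$ and $\rho(y',\sigma_I)\le C|\Phi(y)-\Phi(y')|+C\sqrt\delta$. Since $g$ is caloric and $1$-Lipschitz at each time, it changes by at most $\rho$ between two points. Therefore
$$g(y)-g(y')\le C|\Phi(y)-\Phi(y')|+C(\eta+\delta/\theta+\sqrt\delta).$$
Let $\delta\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Decay of the error}\label{ss:decay}
The point of the next lemma is that $M$ does not depend on $\theta$.

\begin{lemma}\label{l:decay}
Suppose that the sequence is saturated. There are $o'\in U$, $t>0$ and $M<\infty$ such that for every small dyadic $\theta$ there is a slice $S\subset N(o,\alpha)$ of time $s(o')+t$ with $\nu_t^{o'}(S)\ge1/4$ and
$$\Lambda_i(z,C\theta)\ge\Lambda_i-M\eps\qquad\text{for all }z\in S,\ i\le k .$$
\end{lemma}
\begin{proof}
For $k=0$ this follows from Lemma \ref{l:H}. Let $k\ge1$, and normalize $\Phi(o)=0$.

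\textbf{Step 1.} Let $l$ be large and then $\delta$ small. Take a $\delta$-frame near $o$ and steer it $l$ times with common targets, adding $\delta$ to the lengths each time. We obtain pairs of length at least $l\delta$ whose first points lie within $2H\delta$ of a point $o'\in N(o,(l+3)H\delta)$. By Lemma \ref{l:krylov}, choose $t\in[\delta^2,2\delta^2]$ such that, for the walk from $o'$, the limit law $\pi$ of $Z_t$ is absolutely continuous. Put $s=s(o')+t$. For small $\delta$ this walk leaves $N(o,\alpha/2)$ by time $s$ with probability at most $1/16$.

Let $S_i$ be the set of $x\in N(o,\alpha/2)$ of time $s$ that begin a pair of length $\delta$ with $\psi_i\le M_0\eps$. Lengths are rounded down to a whole number of edges in this proof.

Run the ordinary coupling from the $i$-th long pair for time $t$, stopping if either walk leaves $N(o,\alpha/2)$. The martingale $u_i(Y)-u_i(X)$ starts above $l\delta-o(1)$ and has variance at most $C\delta^2$. Also $\psi_i$ is a nonnegative supermartingale starting at $O(\eps)$. So $X$ ends in $S_i$ with probability as close to $1$ as we like, if $l$, $1/\delta$ and $M_0$ are chosen large in this order. By Lemma \ref{l:contig}, applied to the complement of $S_i$, we can arrange that $\nu_t^{o'}(S_i)\ge1-1/(4k)$.

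Let $F\subset\R^k$ be the compact set of limits of $\Phi(x)$ with $x\in\bigcap_{i\le k}S_i$. Then $\pi(F)\ge1/2$.

\textbf{Step 2.} Let $\Gamma_i(M)$ be the set of $w\in\R^k$ with the following property: for every dyadic $\theta\le1/M$ there is a pair $(x,y)$ of time $s$ and length $\theta$ with
$$x\in N(o,\alpha),\qquad\Phi(x)\to w,\qquad\psi_i(x,y)\le M\theta\eps .$$
These sets increase with $M$. They are closed, being intersections of ultralimits of sets. We claim that their union contains Lebesgue almost every point of $F$. In this step $v_i$ denotes the limit vector.

Let $w\in F$. Take a corresponding pair $(x,y)$ of length $\delta$, and let $\gamma:[0,\delta]\to N(o,\alpha)$ be a geodesic joining it. By \eqref{e:direction}, $\Phi(\gamma(h))\to w+hv_i$. The function
$$h\longmapsto\lim\psi_i(x,\gamma(h))/\eps$$
is nondecreasing and bounded by $M_0$, so it has a finite derivative almost everywhere. At each such $h$, additivity of $\psi_i$ shows that $w+hv_i\in\Gamma_i(M)$ for some $M$.

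Now fix a line parallel to $v_i$. The open segments $(w,w+\delta v_i)$ with $w\in F$ cover all but finitely many points of $F$ on this line, and countably many of these segments suffice. Fubini's theorem proves the claim.

Since $\pi$ is absolutely continuous, $\Gamma=\bigcap_{i\le k}\Gamma_i(M_1)$ has $\pi(\Gamma)\ge1/3$ for some $M_1$.

\textbf{Step 3.} Let $S$ be the set of $z\in N(o,\alpha)$ of time $s$ with $\operatorname{dist}(\Phi(z),\Gamma)<\theta$. Then $\nu_t^{o'}(S)\ge1/3-1/16-o(1)\ge1/4$.

For $z\in S$ and $i\le k$ there is a pair $(x,y)$ as in Step 2 with $|\Phi(x)-\Phi(z)|\le2\theta$. Lemma \ref{l:inject} gives $W_1(\nu^x_{\theta^2},\nu^z_{\theta^2})\le C\theta$. Hence
\begin{equation}\label{e:include}
\text{the slice of }N(x,H\theta)\text{ at time }s+\theta^2\text{ lies in }N(z,C\theta).
\end{equation}
Steer $(x,y)$ once, at scale $\theta$ and with target $x$. The result is a pair of length $\theta+o(1)$ in $N(z,C\theta)$ with $\psi_i\le CM_1\theta\eps$. On some edge of its geodesic, $u_i$ has slope at least $1-CM_1\eps$. On that edge $\|\nabla\Phi\|_i\ge\Lambda_i(1-CM_1\eps)$.
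\end{proof}

\subsection{The dichotomy}
We return to the original units. Let $\vol(p,r)$ be the largest cardinality of a slice of $N(p,r)$. For a point $p$ over the vertex $x$ we have $|B_x(r)|\le\vol(p,r)\le\V_G(2r)$.

\begin{prop}\label{p:step}
Given $k\ge0$, $\eta>0$ and a sufficiently small $\eps'>0$, there are $\bar\eps>0$ and $R$ with the following property. Let $\Phi$ be a $(k,\eps)$-chart at $(p,r)$, with $\eps\le\bar\eps$ and $r\ge R$. Then there is $(p',r')$ with $r/R\le r'\le r/2$ for which one of the following holds.
\begin{enumerate}[(a)]
\item There is a $(k+1,\eps')$-chart at $(p',r')$, and $\vol(p,r)\le R\vol(p',r')$.
\item The same $\Phi$ and $a_i$ form a $(k,\eps/2)$-chart at $(p',r')$. Moreover $N(p',Lr')\subset N(p,(L-1)r)$, and
$$\Lambda_i(p',r')\ge\Lambda_i(p,r)-\sqrt\eps/4,\qquad\vol(p,r)\le(r/r')^{k+\eta}\vol(p',r').$$
\end{enumerate}
\end{prop}
\begin{proof}
Otherwise, counterexamples for $\bar\eps=1/n$ and $R=n$ form a $k$-sequence. We rescale it as before. By Lemma \ref{l:basic}(a) and (b), for $z\in U$ and fixed $t>0$,
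\begin{equation}\label{e:volume}
\nu_t^z(S)\ge1/4\quad\Longrightarrow\quad\vol(p,1)\le C(t)|S| .
\end{equation}

\textbf{Case 1.} The sequence is not saturated. Then there is a $(k+1,\eps')$-chart at some $(z,\theta)$. Apply \eqref{e:volume} to the slice of $N(z,\theta)$ with $t=(\theta/H)^2$. We see that (a) holds for almost all $n$, a contradiction.

\textbf{Case 2.} The sequence is saturated. Take $S$ from Lemma \ref{l:decay}. Choose at most $C\theta^{-k}$ points of $S$ whose images are $\theta$-dense in $\Phi(S)$. As in \eqref{e:include}, with probability at least $15/16$ the walk from any point of $S$ lies, after time $\theta^2$, in $N(z,C\theta)$ for one of the chosen points $z$. By Lemma \ref{l:basic}(b) and \eqref{e:volume}, one of them satisfies
$$\vol(p,1)\le C'\theta^{-k}\vol(z,C\theta),$$
where $C'$ does not depend on $\theta$.

Fix an integer $J>2kM$, and let $\theta$ be so small that $L^JC\theta\le1$. For $0\le j\le J$, the numbers $\Lambda_i(z,L^jC\theta)$ increase with $j$ and lie in $[\Lambda_i-M\eps,\Lambda_i]$. So for some $j<J$ all $k$ increments from $j$ to $j+1$ are at most $\eps/2$. Put $p'=z$ and $r'=L^jC\theta$.

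For almost all $n$ we have $M\eps\le\sqrt\eps/4$. Since $\frac34\sqrt\eps\ge\sqrt{\eps/2}$, the map $\Phi$ is a $(k,\eps/2)$-chart at $(p',r')$. Finally, $J$ does not depend on $\theta$, so $C'\theta^{-k}\le(r')^{-k-\eta}$ for small $\theta$. Thus (b) holds for almost all $n$, a contradiction.
\end{proof}

\section{Proofs of the main theorems}\label{s:proof}
Let $k$ be the largest integer for which $G$ has a $k$-sequence. It exists by Lemma \ref{l:krylov}(a), since there are always $0$-sequences. For a sufficiently small $\eps^{(k+1)}>0$ there are no $(k+1,\eps^{(k+1)})$-charts at large scales.

\subsection{The upper bound}
Fix $\eta>0$. For $j=k,k-1,\dots,0$, apply Proposition \ref{p:step} with $j$ coordinates and $\eps'=\eps^{(j+1)}$, and choose a small $\eps^{(j)}\le\bar\eps$.

Start with the $(0,\eps^{(0)})$-chart at an arbitrary $(p,r)$. Apply the proposition repeatedly, until the scale falls below a large constant $R_*=R_*(G,\eta)$. The number of coordinates never exceeds $k$, so alternative (a) occurs at most $k$ times. The final scale lies in $[1,R_*]$, and the final volume is at most $\V_G(2R_*)$. Multiplying the volume inequalities gives
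\begin{equation}\label{e:upper}
\V_G(r)\le C(G,\eta)\,r^{k+\eta}.
\end{equation}
As $G$ is infinite, this also shows that $k\ge1$.

\subsection{The Euclidean limit}
We prove Theorem \ref{t:flat} and the lower bound in \eqref{e:main} together.

\textbf{Step 1: an exact chart.}
Take a $k$-sequence and iterate Proposition \ref{p:step}, with $\eta=1$, until the scale is below $R_*$. Only alternative (b) can occur, and the errors are halved each time. We reach $(p_n',r_n')$ with $r'_n\le R_*$ and
$$\Lambda_i(p_n',r_n')\ge\Lambda_i(p_n,Lr_n)-\eps_n-\sqrt{\eps_n},\qquad N(p_n',r_n)\subset N(p_n,Lr_n).$$
Use $p_n'$ as the origin of space and time, and subtract $\Phi_n(p'_n)$ from $\Phi_n$. On bounded subsets of $[0,\infty)\times V$ we eventually have $|\nabla\Phi_n|\le1$ and $|\partial_s\Phi_n|\le D$. Along a subsequence, the vectors $a_i$ and the numbers $\Lambda_i(p_n,Lr_n)$ converge, and we obtain a local limit $G_\infty$ with a caloric map $\Phi$ on $[0,\infty)\times V_\infty$.

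In the limit $\|\nabla\Phi\|_i\le\Lambda_i$ everywhere. Equality holds on some edge at a time at most $s_*=R_*^2$. Let $v_i$ be the increment of $\Phi$ on this edge. By \eqref{e:indep}, $v_1,\dots,v_k$ is a basis. Define $u_i$ and $\psi_i\ge0$ for $i\le2k$ as before.

\textbf{Step 2: exact edges at every vertex.}
Call a pair of vertices \emph{$i$-exact} if $\psi_i$ vanishes on it at all times $s\ge s_*$. Under the coupling on $G_\infty$, $\psi_i$ is a nonnegative supermartingale. Every accessible state has positive probability at every later time. So if $\psi_i$ vanishes on a pair at one time, it vanishes from that time on at all accessible pairs.

Hence there is an $i$-exact edge, and the $i$-exact pairs are closed under the jumps of the coupling. They are also closed under concatenation and under passing to a piece of a geodesic. On these pairs $d$ equals the increment of $u_i$, so $\LL d=0$.

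Start from an $i$-exact edge and use $\PP^{-q_0}$. Then $d_t$ has bounded jumps, bounded jump rate and drift $q_0$ until it hits zero. So with positive probability it never hits zero and $d_t/t\to q_0$. On the other hand $X$ is the random walk on $G_\infty$. By \eqref{e:upper} and the Davies--Gaffney--Grigor'yan Lemma \cite[Theorem 1.1]{BHY}, which gives $p_t(x,y)\le Ce^{-c(\gamma)t}$ for $d(x,y)\ge\gamma t$, we have $d(X_0,X_t)/t\to0$ in probability.

Thus for every vertex $z$ there is an $i$-exact pair $(x,y)$ with $d(x,y)>2d(x,z)$. Move $x$ to $z$ by jumps of the coupling. Each jump changes the length by at most $2$, so the pair stays nontrivial. We conclude that an $i$-exact edge starts at every vertex, for every $i\le2k$.

From now on write $\Phi=\Phi(s_*,\cdot)$. By \eqref{e:direction}, $\Phi$ increases by exactly $v_i$ along an $i$-exact edge. Therefore
\begin{equation}\label{e:onto}
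\Phi(B_z(r))\supset\Big\{\Phi(z)+\sum_{i=1}^kl_iv_i:\ l\in\Z^k,\ \sum_i|l_i|\le r\Big\}.
\end{equation}
Every ball of $G_\infty$ occurs in $G$. Hence $\V_G(r)\ge\V_{\Z^k}(r)$, which completes the proof of Theorem \ref{t:growth}.

\textbf{Step 3: bounded fibers.}
The map $\Phi:V_\infty\to\R^k$ is Lipschitz. By \eqref{e:onto}, it is a quasi-isometry provided that $|\Phi(y)-\Phi(y')|\le k$ forces $d(y,y')$ to be bounded.

Let $(x,y)$ be $i$-exact of length $\ell$, let $x'$ be any vertex and let $\ell'\ge0$ be an integer. Move the pair by the coupling, and then shorten or extend it. This gives an $i$-exact pair $(x',y')$ of length $\ell'$ with
\begin{equation}\label{e:lift}
d(y,y')\le3d(x,x')+|\ell-\ell'| .
\end{equation}

Now suppose that $|\Phi(y)-\Phi(y')|\le k$, and let $z_0,\dots,z_R$ be a geodesic from $y$ to $y'$. Choose integers $c_j^i\ge0$, equal to zero for $j=0$ and $j=R$, with
$$\Big|\Phi(z_j)+\sum_{i=1}^{2k}c_j^iv_i-\Phi(y)\Big|\le C,\qquad|c_{j+1}^i-c_j^i|\le C .$$
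Attach to $z_j$ a chain of $2k$ consecutive pairs, of which the $i$-th is $i$-exact of length $c_j^i$. By \eqref{e:lift}, the chains can be chosen successively so that their ends $\sigma_j$ satisfy $d(\sigma_j,\sigma_{j+1})\le C$. Moreover $\sigma_0=y$, $\sigma_R=y'$ and $|\Phi(\sigma_j)-\Phi(y)|\le C$.

Let $w=\sum l_iv_i$ with $l\in\Z^k$ and $\sum|l_i|\le R/4$. By \eqref{e:onto} we can move $y$ and $y'$ by at most $R/4$ each so that $\Phi$ increases by $w$. The new vertices are at least $R/2$ apart. The preceding construction, applied to them, produces at least $R/C$ vertices of $B_y(R)$ on which $|\Phi-\Phi(y)-w|\le C$. As $w$ varies, each vertex is counted a bounded number of times. Hence $|B_y(R)|\ge cR^{k+1}$. By \eqref{e:upper}, $R$ is bounded. This proves Theorem \ref{t:flat}.\qed

\section{Applications}\label{s:app}
Throughout this section $G$ and $k$ are as in Theorem \ref{t:growth}, and constants may depend on $G$.

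\subsection{Heat kernel estimates}
\begin{coro}
For every $\eta>0$ and all $t\ge2$,
$$c(\eta)\,t^{-k/2-\eta}\le\inf_{x\in V}p_t(x,x)\le Ct^{-k/2}.$$
\end{coro}
\begin{proof}
By Lemma \ref{l:H}, $\nu_{t/2}^x$ gives mass at least $1/2$ to a set $S$ of diameter at most $2H\sqrt t$. By the Cauchy--Schwarz inequality,
$$p_t(x,x)=\sum_y\frac{\nu_{t/2}^x(y)^2}{m(y)}\ge\frac1{4m(S)},$$
and \eqref{e:upper} gives the lower bound. The estimate $\sup_xp_t(x,x)\le Ct^{-k/2}$ holds on $\Z^k$ and is invariant under quasi-isometries of graphs of bounded geometry \cite{CSC}. So it holds on $G_\infty$. The heat kernel of $G_\infty$ is a pointwise limit of heat kernels of $G$, which gives the upper bound.
\end{proof}

\subsection{Large-scale geometry}
\begin{coro}
The asymptotic dimension of $G$ equals $k$.
\end{coro}
\begin{proof}
Papasoglu \cite{Pap} proved that a graph with $\V_G(r)=o(r^{k+1})$ has asymptotic dimension at most $k$. Conversely, the covers in the definition of asymptotic dimension pass to local limits by a diagonal argument. By Theorem \ref{t:flat}, one such limit has asymptotic dimension $k$.
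\end{proof}

The growth degree is a quasi-isometry invariant of graphs of bounded degree. So a graph of non-integer growth degree, such as a Sierpi\'nski gasket or carpet graph, is not quasi-isometric to any graph of bounded geometry and nonnegative Ollivier curvature. For groups we obtain the following extension of \cite{BHM,BB}, in which the curved graph need not have any symmetry.

\begin{coro}
If a finitely generated group $\Gamma$ is quasi-isometric to $G$, then $\Gamma$ has a subgroup of finite index isomorphic to $\Z^k$.
\end{coro}
\begin{proof}
Let $(G,x_n)$ converge to $G_\infty$. Compose a quasi-isometry $G\to\Gamma$ with left translations so that $x_n$ is sent to the identity. A subsequence of these maps converges to a quasi-isometry $G_\infty\to\Gamma$. Thus $\Gamma$ is quasi-isometric to $\Z^k$, and every such group is virtually $\Z^k$ \cite{Gro,Pan}.
\end{proof}

\end{document}
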